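\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Span}{Span}

\title{Positive curvature on two quotients of $S^7\times S^7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
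Kerin found metrics with almost positive curvature on the quotients $M^{13}$ and $N^{11}$ of $S^7\times S^7$ by the diagonal Hopf actions of $S^1$ and $S^3$. We show that both manifolds admit positive sectional curvature. On $N^{11}$ the metric can be chosen so that the projection to $S^4$ is a Riemannian submersion. Its fibre $S^7$ has larger dimension than the base.
\end{abstract}

\maketitle

For a long time the closed, simply connected manifolds known to have positive sectional curvature were the rank-one symmetric spaces and some examples in dimensions $6,7,12,13$ and $24$ (see Ziller \cite{Zi}). The list grew quickly in 2026. Preprints have added $S^2\times S^2$ (Brendle and Hung \cite{BH}), $S^2\times S^3$ and $S^3\times S^3$ (Guo, Fang and Lu \cite{GFL1,GFL2}), circle bundles over $S^2\times S^2$ (Ottenburger \cite{Ot}), $S^7\times S^7$ (Li and Petersen \cite{LP1}) and many exotic spheres (see, for example, \cite{Ou,HLY,GG}).

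This paper concerns the quotients by the diagonal Hopf actions
$$M^{4n-3}=(S^{2n-1}\times S^{2n-1})/S^1,\qquad N^{8n-5}=(S^{4n-1}\times S^{4n-1})/S^3,$$
where $n\ge2$. Projection to the first factor makes them sphere bundles over $\C P^{n-1}$ and $\HH P^{n-1}$. A metric has \emph{almost positive curvature} if all $2$--planes have positive curvature at an open dense set of points. Kerin \cite[Theorem A]{Ke} constructed such metrics on $M^{13}$ and $N^{11}$, with the bundle projections being Riemannian submersions.

\begin{main}\label{A}\
\begin{enumerate}
\item Both $M^{13}$ and $N^{11}$ admit metrics with positive sectional curvature.
\item The metric on $N^{11}$ can be chosen so that the bundle projection $N^{11}\to S^4$, with fibre $S^7$, is a Riemannian submersion.
\end{enumerate}
\end{main}

These metrics are not quotients of positively curved metrics on $S^7\times S^7$. Indeed, by Berger's theorem no such metric is invariant under a free circle action.

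The Petersen--Wilhelm conjecture predicted that a Riemannian submersion from a closed positively curved manifold satisfies $\dim(\text{fibre})<\dim(\text{base})$. Cavenaghi, Georgiev and Speran\c ca \cite{CGS} and Li and Petersen \cite{LP1,LP2} have found counterexamples, in all of which the two dimensions are equal. Theorem \ref{A} shows that the non-strict inequality fails as well. To our knowledge, no earlier example does so.

\begin{main}\label{B}\
\begin{enumerate}
\item For every $n\ge2$, both $M^{4n-3}$ and $N^{8n-5}$ admit almost positive curvature, with the bundle projection a Riemannian submersion.
\item $M^9$ admits positive curvature.
\item $M^5=S^2\times S^3$ admits positive curvature, with the projection to $S^2$ a Riemannian submersion.
\end{enumerate}
\end{main}

Other infinite families with almost positive curvature are due to Wilking \cite{Wi} and to DeVito and West \cite{DW}. Two questions remain open here. We do not know whether $M^{13}\to\C P^3$ can be a Riemannian submersion in positive curvature, nor whether the manifolds of dimension greater than $13$ in Theorem \ref{B} admit positive curvature.

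We start from iterated Cheeger deformations \cite{Ch}, as do \cite{Ke} and \cite{LP1}. Minimising over planes near the flat ones, and removing the last flat tori by a cubic term, are ideas of Brendle and Hung \cite{BH}. For $M^{13}$ we use the short circle fibres and the fibre-dependent trace-free tensor of Guo, Fang and Lu \cite{GFL1}. Lemma \ref{orth} was suggested by the second-order positivity on orthogonal circles found by Li and Petersen \cite{LP1}. For $N^{11}$ we use a different mechanism. A change of connection makes most of the flat tori positively curved, and an Euler--Arnold flow then spreads this curvature to the others.

Section \ref{s1} collects curvature formulas, and Section \ref{s2} describes the initial metrics and proves Theorem \ref{B}(1). We treat $N^{11}$ and $M^5$ in Section \ref{s3}, and $M^{13}$ and $M^9$ in Section \ref{s4}. The topology is recorded in Section \ref{s5}.

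\section{Cometrics and curvature}\label{s1}

We describe a metric on a manifold $S$ by its \emph{cometric} $H$, the dual quadratic form on covectors. For covectors $\xi,\eta$ with dual vectors $U,V$, put
$$\kappa(\xi,\eta)=\ip{R(U,V)V,U}.$$
When $H$ varies, the covectors are held fixed. We write $H_{\xi\eta}$ for $H(\xi,\eta)$.

Let a compact group $G$ act isometrically on $S$, and fix a bi-invariant inner product on $\g$. Denote the action field of $z\in\g$ by $z^\#$, and define the moment map by $\ip{\mu(\xi),z}=\xi(z^\#)$. Give $G$ the right-invariant cometric defined by a positive definite form $B$ on $\g$. Then $G\times S\to S$, $(g,p)\mapsto gp$, is a Riemannian submersion onto the cometric $H+B(\mu)$. By O'Neill's formula,
\begin{equation}\label{cheeger}
\kappa_{H+B(\mu)}(\xi,\eta)\ge\kappa_H(\xi,\eta)+\kappa_B(\mu(\xi),\mu(\eta)).
\end{equation}
For $B=t|\cdot|^2$ the last term is $\frac{t^3}{4}|[\mu(\xi),\mu(\eta)]|^2$.

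Now let $\xi,\eta$ be closed $1$--forms. Then $\nabla_VV=\frac12\nabla H_{\eta\eta}$ and $\nabla_UV=\frac12(\nabla H_{\xi\eta}+[U,V])$, so
\begin{equation}\label{RUV}
R(U,V)V=\tfrac12\nabla_U\nabla H_{\eta\eta}-\tfrac12\nabla_V(\nabla H_{\xi\eta}+[U,V])-\nabla_{[U,V]}V.
\end{equation}
Pairing with $U$ gives Mario's formula (Micheli, Michor and Mumford \cite{MMM}):
\begin{equation}\label{mario}
\begin{split}
\kappa(\xi,\eta)={}&\tfrac12\big(UUH_{\eta\eta}+VVH_{\xi\xi}-(UV+VU)H_{\xi\eta}\big)\\
&+\tfrac14\big(|dH_{\xi\eta}|^2-\ip{dH_{\xi\xi},dH_{\eta\eta}}\big)-\tfrac34|[U,V]|^2.
\end{split}
\end{equation}
Call $\xi,\eta$ \emph{adapted along} a submanifold $L$ if $U,V$ are tangent to $L$ and $[U,V]$, $dH_{\xi\xi}$, $dH_{\xi\eta}$, $dH_{\eta\eta}$ vanish at the points of $L$. For example, the parallel covectors of a totally geodesic flat surface have adapted extensions, given by Fermi coordinates.

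\begin{lem}\label{adapted}
Let $\xi,\eta$ be adapted along $L$, and let $p\in L$. As a function on pairs of covectors, $\kappa$ vanishes at $(\xi_p,\eta_p)$, as does its differential. The first variation of $\kappa$ there under $H+\tau h$ is
$$\tfrac12(UUh_{\eta\eta}+VVh_{\xi\xi})-UVh_{\xi\eta}.$$
\end{lem}

\begin{proof}
By \eqref{RUV}, $R(U,V)V=R(V,U)U=0$ on $L$. This deals with variations of the covectors at $p$. If $df=0$ along $L$, then $Uf$ and $Vf$ vanish to second order along $L$. So the function \eqref{mario} vanishes to second order along $L$, which deals with variations of the point. For the same reason, only derivatives of $h$ contribute to the first variation of \eqref{mario}.
\end{proof}

\section{The initial metrics}\label{s2}

Let $\F=\C$ or $\HH$, let $K$ be its group of unit scalars, and let $G=U(n)$ or $Sp(n)$. Regard $\F^n$ as a right vector space, with $\ip{v,w}=\Re v^*w$. Let $S$ be the product of two copies of its unit sphere, with $G$ and $K$ acting diagonally. Our manifolds are the quotients $S/K$.

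Kerin defines $M^{13}$ and $N^{11}$ as quotients of $Spin(8)/G_2$ by $Spin(2)$ and $Spin(3)$. This space is the product of the unit spheres in the two half-spin representations, each of which restricts to $\HH\oplus\HH$ on $Spin(3)$. So the two definitions agree.

Using the round metric, write a covector at $(x,y)\in S$ as $(X,Y)$, with $X\perp x$ and $Y\perp y$. The moment maps of $G$ and of the full rotation group of $\F^n$ are $\mu=\mu_1+\mu_2$ and $\omega=\omega_1+\omega_2$, where
$$\mu_1=Xx^*-xX^*,\quad\mu_2=Yy^*-yY^*,\quad\omega_1=x\wedge X,\quad\omega_2=y\wedge Y.$$
Here $(x\wedge X)v=\ip{x,v}X-\ip{X,v}x$. The squared norms are $\frac12\Re\tr z^*z$, with the trace taken over $\F$ for $\mu$ and over $\R$ for $\omega$. Put
$$H_{t,s}=|X|^2+|Y|^2+t|\mu|^2+s|\omega|^2,\qquad t,s\ge0.$$

Let $\cG$ be the compact bundle of $2$--planes of covectors which annihilate the $K$--orbits, that is, which satisfy $x^*X+y^*Y=0$. We regard $\kappa$ as a function on $\cG$ by using bases orthonormal for the round metric. If a $K$--invariant cometric has $\kappa>0$ on $\cG$, then $S/K$ is positively curved by O'Neill's formula. If its value on the covectors $(X,0)$ with $x^*X=0$ is independent of $y$, then $S/K\to\F P^{n-1}$ is a Riemannian submersion for a suitable metric on the base.

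\begin{prop}\label{back}
Let $(X,Y)$ and $(X',Y')$ have moments $\mu,\omega$ and $\mu',\omega'$. Then
\begin{equation}\label{squares}
\kappa_{t,s}\ge|X\wedge X'|^2+|Y\wedge Y'|^2+\tfrac{t^3}4|[\mu,\mu']|^2+\tfrac{s^3}4|[\omega,\omega']|^2.
\end{equation}
For fixed $t>0$ there is $c>0$ such that, for all $s\in[0,1]$,
\begin{equation}\label{oneill}
\kappa_{t,s}\ge c\,s^2\,|[\omega,\omega']_\g|^2,
\end{equation}
where the subscript denotes orthogonal projection to $\g$.
\end{prop}

\begin{proof}
Two applications of \eqref{cheeger} give \eqref{squares}. For \eqref{oneill}, let $s>0$ and consider the composite submersion $(g,g',p)\mapsto gg'p$. The horizontal lift of the first covector at $(1,1,p)$ is $(t\mu,s\omega,(X,Y))$. For $z\in\g$, the flow
$$(g,g',p)\mapsto(ge^{-\tau z},e^{\tau z}g'e^{-\tau z},e^{\tau z}p)$$
defines a vertical Killing field. Its length at $(1,1,p)$ is at most $C|z|$, independently of $s$. Its covariant derivative, evaluated on the two lifts, is
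$$\pm\tfrac t2\ip{z,[\mu,\mu']}+s\ip{z,[\omega,\omega']}+\ip{zX,X'}+\ip{zY,Y'}.$$
This is a component of O'Neill's $A$--tensor, so it is bounded by $C|z|\sqrt{\kappa_{t,s}}$. By \eqref{squares}, the same bound holds for every summand other than the second. Hence it holds for the second.
\end{proof}

Call a plane in $\cG$ \emph{split} if it has a basis $(X,0),(0,Y)$. We then take $X,Y$ to be unit vectors, and necessarily $x^*X=y^*Y=0$. The first two terms in \eqref{squares} vanish exactly on split planes.

\begin{proof}[Proof of Theorem \ref{B}(1)]
Use $H_{0,1}$, for which the projection is a Riemannian submersion. A plane with $\kappa=0$ is split and has $[\omega_1,\omega_2]=0$. So the real planes $\Span\{x,X\}$ and $\Span\{y,Y\}$ are equal or orthogonal. In the first case $x^*y$ is real, and in the second it is imaginary. Off these two nowhere dense closed sets the curvature is positive.
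\end{proof}

Let $\cZ$ be the set of split planes with $[\mu_1,\mu_2]=0$.

\begin{lem}\label{clean}
For fixed $t>0$ there is $c>0$ with $\kappa_{t,s}\ge c\dist(\cdot,\cZ)^2$ for all $s\ge0$.
\end{lem}

\begin{proof}
Choose an orthonormal basis of the plane with $X\perp X'$, $Y\perp Y'$ and $|X|\ge|X'|$. If $\kappa=\kappa_{t,s}$ is small, then \eqref{squares} shows that $|X'|$ and $|Y|$ are $O(\sqrt\kappa)$. Hence so are $x^*X$ and $y^*Y'$. The plane is therefore within $O(\sqrt\kappa)$ of a split plane with $[\mu_1,\mu_2]=O(\sqrt\kappa)$.

On split planes, $\mu_1$ and $\mu_2$ lie in a fixed adjoint orbit $\mathcal O$, and $(y,Y)\mapsto\mu_2$ is a fibration. The Killing field $[\mu_1,\cdot]$ on $\mathcal O$ has length comparable to the distance from its zero set. The lemma follows.
\end{proof}

A split plane has a \emph{standard extension} $\xi,\eta$ to closed forms. These are the differentials of local distance functions on the two copies of $\F P^{n-1}$, pulled back to $S$. Then $X,Y$ become unit horizontal geodesic fields. For $H=H_{t,s}$ we have
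\begin{gather*}
H_{\xi\xi}=H_{\eta\eta}=1+t+s,\qquad H_{\xi\eta}=tb_0+sb_1,\\
U=X+t\mu_1^\#+s\omega_1^\#,\qquad V=Y+t\mu_2^\#+s\omega_2^\#,
\end{gather*}
where $b_0=\ip{\mu_1,\mu_2}$ and $b_1=\ip{\omega_1,\omega_2}$. The function $b_0$ is critical wherever $[\mu_1,\mu_2]=0$, and $b_1$ is critical wherever $[\omega_1,\omega_2]=0$. Note also that $[\omega_1,\omega_2]_\g$ is, up to scale, the gradient of $b_1$ with respect to the action of $G$ on $(y,Y)$ alone.

Let $L\subset S$ be the preimage of the product of the geodesics in $\F P^{n-1}$ determined by $X$ and $Y$. It is foliated by the tori $T$ tangent to the commuting fields $X,Y$. The moments $\mu_1,\mu_2$ are constant on $L$.

A split plane is of \emph{type I} if $\mu_1=\pm\mu_2$. We choose the sign of $Y$ so that $\mu_1=\mu_2$. Then
\begin{equation}\label{typeI}
y=(x\cos u+X\sin u)q,\qquad Y=(-x\sin u+X\cos u)q,\qquad q\in K.
\end{equation}
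The parameter $q$ is constant on each $T$. On $L$ we have $\mu_1^\#=\mu_2^\#=X+Y$ and $b_1=(\Re q)^2$. In particular, for $s=0$ the standard extension is adapted along $L$.

\section{Positive curvature on $N^{11}$ and $M^5$}\label{s3}

In this section $n=2$. Let $\cE_1$ and $\cE_2$ be the sets of type I planes with $q$ real and $q$ imaginary respectively, and let $\cE=\cE_1\cup\cE_2$. The function $\theta=|\Re q|\,|\Im q|$ is comparable to the distance of $q$ from these two loci.

On a torus $T$ belonging to $\cE_1$ we have $\omega_1=\omega_2$ and $\omega_1^\#=X+Y$. On one belonging to $\cE_2$ the two real planes are orthogonal, $\omega_1^\#=X$ and $\omega_2^\#=Y$. In both cases the standard extension is adapted along $T$ for every $H_{t,s}$, and $T$ is totally geodesic and flat.

Let $\cV$ be the space of traceless Hermitian $2\times2$ matrices, with $|A|^2=\frac12\Re\tr A^2$. For $A\in\cV$ put
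$$\nu_1(A)=\Im(x^*AX),\qquad\nu_2(A)=\Im(y^*AY).$$
These are constant along horizontal great circles. If $\F=\HH$, then $\cV\cong\R^5$ and the adjoint action identifies $\mathfrak{sp}(2)$ with $\mathfrak{so}(5)$. Taking $x,X$ as a basis of $\HH^2$, one sees that on split planes $\nu_i$ has a $2$--dimensional kernel $P_i$ and maps $P_i^\perp$ isometrically onto $\Im\HH$. Moreover, $\mu_i$ acts as twice a unit bivector spanning $P_i$.

For $\sigma\in\cG$ near the type I planes, let $\sigma'$ be a nearest type I plane. Write $d=\dist(\sigma,\sigma')$ and $\theta=\theta(\sigma')$.

\begin{lem}\label{zeroset}
Fix $t>0$. For $0<s\le1$ we have $\kappa_{t,s}>0$ off $\cE$. Near the type I planes, $\kappa_{t,s}\ge c(d^2+s^2\theta^2)$, with $c>0$ independent of $s$.
\end{lem}

\begin{proof}
On type I planes, a suitable element of $\g$ acting on $(y,Y)$ replaces $q$ by $e^{\tau w}q$, for any $w\in\Im\F$. Since $b_1=(\Re q)^2$, this gives $|[\omega_1,\omega_2]_\g|\ge c\theta$. The estimate now follows from \eqref{oneill} and Lemma \ref{clean}.

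It remains to show that a plane in $\cZ$ with $[\omega_1,\omega_2]_\g=0$ is of type I. For $\F=\C$ this is clear, as commuting elements of $\mathfrak{su}(2)$ are proportional. For $\F=\HH$ use the orthogonal decomposition
$$\mathfrak{so}(8)=\mathfrak{sp}(2)\oplus\mathfrak{sp}(1)\oplus(\cV\otimes\Im\HH),$$
in which $A\otimes w$ acts by $v\mapsto Avw$. On split planes it gives
$$4b_1=b_0+\tr(\nu_1^T\nu_2).$$
Both $b_0$ and $b_1$ are critical under the action of $G$ on $(y,Y)$. So $\nu_1^T\nu_2$ is orthogonal to $\mathfrak{so}(5)$, that is, symmetric. Its image is $P_1^\perp$ and its kernel is $P_2$. Hence $P_1=P_2$.
\end{proof}

We now change the connection. Fix $e\in\cV$ and define the $K$--invariant form
\begin{gather*}
h_e=2\ip{y^*Y,\alpha(X,Y)},\qquad\alpha(X,Y)=\Im(x^*e\tilde X)+\Im(y^*eY),\\
\tilde X=(2\ip{x,y}^2-1)X+2\ip{X,y}y.
\end{gather*}
The purpose of $\tilde X$ is to reverse a sign between $\cE_1$ and $\cE_2$. By \eqref{typeI}, $\tilde X\equiv X$ modulo $\R x$ on $\cE_1$, while $\tilde X=-X$ on $\cE_2$. Define a function on $\cE$ by
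$$\Gamma=|\nu_1(e)|^2\ \text{ on }\cE_1,\qquad\Gamma=\ip{q,\nu_1(e)}^2\ \text{ on }\cE_2.$$

\begin{lem}\label{conn}
Expand the curvature of $H_{2,s}+\eps h_e$ as $\kappa_{2,s}+\eps K_1+\eps^2K_2+O(\eps^3)$. There is a constant $C$, independent of $s\in[0,1]$, such that
\begin{enumerate}
\item $K_2\ge2s\Gamma-Cs^2$ on $\cE$;
\item $|K_1|\le C(sd+s^2\theta+d^2+\theta^2)$ near the type I planes.
\end{enumerate}
\end{lem}

\begin{proof}
Use the standard extension of a type I plane. Since $y^*Y=0$, the functions $H_{\xi\xi},H_{\xi\eta},H_{\eta\eta}$ do not depend on $\eps$. Write $U=U_0+sU_s+\eps U_\eps$, and similarly for $V$. Then
$$U_\eps=(0,y\,\alpha(X,0)),\qquad V_\eps=(0,y\,\alpha(0,Y)).$$
These fields are tangent to $L$, where they move $q$, and they annihilate $b_0$.

Put $\nu=\nu_1(e)$. On $L$ we have $\alpha(0,Y)=\bar q\nu q$. Moreover $\alpha(X,0)=\nu$ on $\cE_1$, and $\alpha(X,0)=-\nu$ on $\cE_2$. So both are constant along every torus $T$ belonging to $\cE$. Consequently $W=[U_0,V_\eps]+[U_\eps,V_0]$ vanishes on such a torus.

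(1) On $T$ we have $dH_{\xi\eta}=0$ and $[U,V]=O(s\eps+\eps^2)$. Hence \eqref{mario} gives
$$K_2=-s\Hess b_1(U_\eps,V_\eps)+O(s^2).$$
In the directions $qw,qw'$, the Hessian of $(\Re q)^2$ is $-2\ip{w,w'}$ for real $q$, and $2\ip{q,w}\ip{q,w'}$ for imaginary $q$. In both cases $-\Hess b_1(U_\eps,V_\eps)=2\Gamma$.

(2) We use three facts.

(a) \emph{$K_1$ vanishes on all type I planes when $s=0$, and on $\cE$ for all $s$.} This follows from Lemma \ref{adapted}, since $h_e$ vanishes on $\Span\{\xi,\eta\}$.

(b) \emph{For $s=0$, the differential of $K_1$ vanishes on $\cE$.} Here $dH_{\xi\eta}=0$ on $L$, and $U,V$ are tangent to $L$ for all $\eps$. On $L$ we have $[U,V]=\eps W+O(\eps^2)$. As $W=0$ on $T$, formula \eqref{RUV} shows that $R(U,V)V$ and $R(V,U)U$ are $O(\eps^2)$ on $T$. This deals with variations of the covectors. In \eqref{mario}, all terms but the last vanish to second order along $L$. The $\eps$--derivative of the last vanishes to second order along $T$, since $[U_0,V_0]$ and $W$ vanish there. This deals with variations of the point.

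(c) \emph{On type I planes, $\partial_sK_1|_{s=0}=O(\theta^2)$.} On $L$ we have $db_0=0$ and $U_0b_1=V_0b_1=0$. So the coefficient of $s\eps$ in \eqref{mario} is
$$-\tfrac12(U_0V_\eps b_1+V_0U_\eps b_1)-\tfrac32\ip{[U_s,V_0]+[U_0,V_s],W}.$$
Both entries of the inner product vanish on $\cE$. Each of the first two terms pairs $db_1=O(\theta)$ with a derivative of $\alpha$ along $T$, which is also $O(\theta)$.

Thus at $\sigma'$ we have $K_1=O(s\theta^2+s^2\theta)$ and $dK_1=O(s+\theta)$. Taylor's theorem gives (2).
\end{proof}

The function $\Gamma$ has zeros, and we next make the flat tori drift across them. Let $m$ be a symmetric endomorphism of $\g$, and put
$$H^\delta=H_{2,s}+\delta\ip{m\mu,\mu}.$$
Let $D$ be the vector field on $\cE$ given at each plane by the infinitesimal action of $m\mu_1\in\g$. It is defined up to sign, so $D^2$ is well defined. Let $\Phi(X,Y)$ be a $K$--invariant bilinear form whose value $\varphi$ on $\cE$ is constant along each torus $T$. Put $h_\Phi=-2\Phi(X,Y)$.

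\begin{lem}\label{drift}
For small $\delta>0$, the curvature of $H^\delta$ is at least $c(d^2+s^2\theta^2)$ near the type I planes, with $c>0$ independent of $s$. On $\cE$, its first variation is $0$ in the direction $h_e$, and $\delta^2D^2\varphi$ in the direction $h_\Phi$.
\end{lem}

\begin{proof}
Apply \eqref{cheeger} to $H_{1,s}$ and $B=1+\delta m$. We have
$$\kappa_B(\mu(\xi),\mu(\eta))\ge-C\delta|\mu(\xi)\wedge\mu(\eta)|^2\ge-C'\delta d^2,$$
because $\mu(\xi)$ and $\mu(\eta)$ are proportional on type I planes. The first claim follows from Lemma \ref{zeroset}.

On a torus $T$ belonging to $\cE$, the covectors $\xi_\pm=(X,\pm Y)$ are parallel for $H_{1,s}$. Their moments are $\mu(\xi_-)=0$ and $\mu(\xi_+)=2\mu_1$. Let $T(u,v)$ be the flat parametrisation whose coordinate fields are dual to $\xi_-,\xi_+$. Let $g(v)$ be the geodesic of $(G,B)$ from $1$ with momentum $2\mu_1$, so that
$$g'g^{-1}=2(1+\delta m)\operatorname{Ad}_g\mu_1.$$
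The surface $(g(v),T(u,v))$ is totally geodesic, flat and horizontal in $G\times S$. Its image is therefore a totally geodesic flat for $H^\delta$, with parallel covectors $g(v)\xi_\pm$.

The form $h_e$ vanishes on the span of these covectors. The values of $h_\Phi$ on them are independent of $u$, and $h_\Phi(g\xi_-,g\xi_-)=2\varphi$. As $\mu_1^\#$ is tangent to $T$, differentiation in $v$ acts on $\varphi$ and $D\varphi$ as $2\delta D$. By Lemma \ref{adapted}, the first variation of $\kappa(\xi_-,\xi_+)$ is $4\delta^2D^2\varphi$. Finally, $\kappa(\xi_-,\xi_+)=4\kappa(\xi,\eta)$.
\end{proof}

We need $D^2\varphi>0$ wherever $\Gamma=0$. The main step uses Manakov's rigid body flow \cite{Ma}. Let $e_1,\dots,e_5$ be an orthonormal basis of $\R^5$, and define $A$ by $Ae_i=e_{i-1}+e_{i+1}$, where $e_0=e_6=0$. Let $D_2$ be the vector field $p'=[Ap+pA,p]$ on unit decomposable bivectors $p\in\mathfrak{so}(5)$. Let $\Sigma$ consist of those $p$ whose plane $P$ meets $\Span\{e_1,e_2\}$ non-trivially.

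\begin{lem}\label{manakov}
There is a quadratic form $Q$ on $\mathfrak{so}(5)$ with $D_2^2Q>0$ on $\Sigma$.
\end{lem}

\begin{proof}
Let a bar denote projection to $\Span\{e_3,e_4,e_5\}$, so that $\Sigma=\{\bar p=0\}$. Write $p=a\wedge b$ with $a,b$ orthonormal. Then $p'=Aa\wedge a+Ab\wedge b$. We may move the frame by $a'=(Ab)^\perp$ and $b'=-(Aa)^\perp$, where $\perp$ denotes projection to $P^\perp$.

At a point of $\Sigma$ choose $a=a_1e_1+a_2e_2$. Then $\bar p'=\overline{Ab}\wedge\bar b$. Let $\Sigma_1=\Sigma\cap\{\bar p'=0\}$, and consider $p\in\Sigma_1$ with $\bar b\ne0$. Then $\overline{Ab}=\lambda\bar b$ for some $\lambda$. So $b_4=\lambda b_5$ and $b_3+b_5=\lambda b_4$, which forces $b_5\ne0$. Differentiating again gives, for some scalar $\vartheta$,
$$\bar p''=(\vartheta\,\overline{Aa}-\overline{A^2a})\wedge\bar b=\big((\vartheta a_2-a_1)e_3-a_2e_4\big)\wedge\bar b.$$
Since $p_{15}=a_1b_5$ and $p_{25}=a_2b_5$, this says that
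$$p_{45}''=-p_{25},\qquad p_{35}''=\vartheta p_{25}-p_{15}.$$
Put $\Sigma_2=\Sigma_1\cap\{p_{25}=0\}$ and $\Sigma_3=\{\pm e_1\wedge e_2\}$. We obtain the following.
\begin{itemize}
\item On $\Sigma$, $D_2^2|\bar p|^2=2|\bar p'|^2$, which vanishes exactly on $\Sigma_1$.
\item On $\Sigma_1$, $D_2^2(-p_{45}p_{25})=p_{25}^2$, which vanishes exactly on $\Sigma_2$.
\item On $\Sigma_2$, $D_2^2(-p_{35}p_{15})=p_{15}^2$, which vanishes exactly on $\Sigma_3$.
\item On $\Sigma_3$, $p'=e_3\wedge e_2$, so $D_2^2(p_{23}^2)=2$.
\end{itemize}
By compactness we may take $Q=p_{23}^2-C_3p_{35}p_{15}-C_2p_{45}p_{25}+C_1|\bar p|^2$, choosing $C_3$, $C_2$, $C_1$ large in this order.
\end{proof}

\begin{lem}\label{alg}
One can choose $e$, $m$ and $\Phi$ so that $D^2\varphi>0$ on $\{\Gamma=0\}\subset\cE$.
\end{lem}

\begin{proof}
For any symmetric bilinear form $Q$ on $\g$, we may include the term $Q(\mu_1,\mu_2)$ in $\Phi$. So every quadratic form in $\mu_1$ is available for $\varphi$.

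Let $\F=\C$. Identify $\mu_1$ with a unit vector $p\in\R^3=\mathfrak{su}(2)$, and choose $e$ so that $\Gamma=p_3^2$. After rescaling $m$ we may take $Dp=(p_2+p_3,p_1,p_1)\times p$. On $\{p_3=0\}$ we have $Dp_3=p_2^2-p_1^2$. Where this also vanishes, $D^2(p_2p_3)=4p_1^2p_2^2>0$. So $\varphi=p_2p_3+Cp_3^2$ works for large $C$.

Let $\F=\HH$. Write $P=P_1$, let $p$ be the unit bivector corresponding to $\mu_1$, and let $\Pi$ be the projection $v\mapsto v^\perp$ to $P^\perp$. The entries of $\Pi$ are restrictions of quadratic forms in $p$. On $\cE_2$ put $r=\nu_1^Tq$, a unit vector in $P^\perp$. Then
\begin{alignat*}{3}
\Gamma&=|e^\perp|^2,&\qquad\nu_1^T\nu_2&=\Pi&&\quad\text{on }\cE_1,\\
\Gamma&=\ip{e,r}^2,&\qquad\nu_1^T\nu_2&=2rr^T-\Pi&&\quad\text{on }\cE_2.
\end{alignat*}
For a symmetric endomorphism $J$ of $\cV$, we may include the term $\tr(J\nu_1^T\nu_2)$ in $\Phi$. Hence we can realise the function $\varphi_1$ which equals $\ip{Jr,r}$ on $\cE_2$ and $\tr(J\Pi)$ on $\cE_1$. After rescaling $m$, the field $D$ moves $p$ and $r$ by the action of $mp\in\mathfrak{so}(5)$.

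Take $e=e_1$, $f=e_2$ and $e'=e+\lambda f$, with $\lambda>0$ small. Choose $J$ so that
$$\ip{Jr,r}=\ip{e,r}\ip{e',r}+\ip{e,r}^2.$$
The endomorphism $m_1p=*(e'\wedge p)$ is symmetric. Its field $D_1$ fixes $p$ and rotates $r$ by $D_1r=\pm e'^\perp\times r$, the cross product being taken in $P^\perp$. In particular it preserves $\ip{e',r}$. On $\cE_2\cap\{\ip{e,r}=0\}$ we find
\begin{align*}
D_1^2\varphi_1&=\lambda^2\big(\ip{e^\perp,e'^\perp}\ip{f,r}^2+2\ip{e^\perp\times f^\perp,r}^2\big)\\
&\ge\lambda^2|e^\perp\times f^\perp|^2-\lambda^3.
\end{align*}
Here we used $|e^\perp\times f^\perp|^2=|e^\perp|^2\ip{f,r}^2+\ip{e^\perp\times f^\perp,r}^2$, which holds as $r\perp e^\perp$. The same lower bound holds on $\cE_1\cap\{\Gamma=0\}$, where $D_1^2\varphi_1=0$ and $e^\perp=0$.

Now put $mp=m_1p+\lambda^3(Ap+pA)$ and $\varphi=\varphi_1+\lambda^{-7/2}Q$, with $Q$ from Lemma \ref{manakov}. Since $D_1$ annihilates all functions of $p$, on $\{\Gamma=0\}$ we get
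$$D^2\varphi\ge\lambda^2|e^\perp\times f^\perp|^2+\lambda^{5/2}D_2^2Q-C\lambda^3.$$
The first term vanishes exactly when $p\in\Sigma$. For small $\lambda$, the second term dominates the third near $\Sigma$, and the first dominates both elsewhere.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A}(2) and \ref{B}(3)]
Take $e,m,\Phi$ from Lemma \ref{alg}. By compactness there are $C_0,c_0>0$ with $2C_0\Gamma+D^2\varphi\ge2c_0$ on $\cE$. Consider
$$H=H_{2,s}+\delta\ip{m\mu,\mu}+\eps h_e+\delta^3h_\Phi,\qquad\eps^2=C_0\delta^5/s.$$
We first fix $s$ small, and then let $\delta\to0$.

Let $\sigma$ be near $\cE$, put $\rho=d+\theta$, and choose $\sigma''\in\cE$ within $O(\rho)$ of $\sigma$. Expand the curvature about $H^\delta$. By Lemma \ref{drift}, the coefficient of $\eps$ vanishes on $\cE$ for every $\delta$, so it equals $K_1(\sigma)+O(\delta\rho)$. The coefficient of $\eps^2$ is $K_2(\sigma'')+O(\delta+\rho)$. The term linear in $h_\Phi$ is $\delta^5D^2\varphi(\sigma'')+O(\delta^3\rho)$. With Lemma \ref{conn} this gives
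\begin{align*}
\kappa(\sigma)\ge{}&c(d^2+s^2\theta^2)-C\eps(sd+s^2\theta)+\delta^5(2c_0-CC_0s)\\
&-C_s\big(\eps\rho^2+(\eps\delta+\eps^2+\delta^3)\rho+\eps^2\delta+\eps^3+\eps\delta^3+\delta^6\big),
\end{align*}
where $c$ and $C$ do not depend on $s$. We have
$$C\eps(sd+s^2\theta)\le\tfrac c2(d^2+s^2\theta^2)+C'C_0s\,\delta^5.$$
Fix $s$ with $(C+C')C_0s<c_0$. As $\delta\to0$, the last line of the estimate is at most $\frac c4(d^2+s^2\theta^2)+o(\delta^5)$ in absolute value. So $\kappa>0$ on a fixed neighbourhood of $\cE$ for all small $\delta$. Outside it, $\kappa>0$ for small $\delta$ by Lemma \ref{zeroset} and compactness.

On covectors $(X,0)$ with $x^*X=0$, the cometric is $(3+s)|X|^2+\delta\ip{m\mu_1,\mu_1}$. This is independent of $y$, so the projection is a Riemannian submersion.
\end{proof}

\section{Positive curvature on $M^{13}$ and $M^9$}\label{s4}

Now let $\F=\C$ and $n\in\{3,4\}$, and put $\gamma=x^*y$. On a split plane,
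$$\mu_1=i(aa^*-bb^*),\qquad a=(x-iX)/\sqrt2,\quad b=(x+iX)/\sqrt2,$$
and similarly for $\mu_2$. If $\mu_1$ and $\mu_2$ commute, their eigenlines for $\pm i$ are pairwise equal or orthogonal. So $\cZ$ is the disjoint union of three compact sets.
\begin{itemize}
\item Type I: both eigenlines are shared.
\item Type II: neither is shared. Then $x,X,y,Y$ is a unitary basis, so $n=4$ and $\gamma=0$.
\item Type III: exactly one is shared. Then $|\gamma|=\frac12$.
\end{itemize}
In each case $L$ is a torus on which $X,Y,\mu_1^\#,\mu_2^\#$ are translation fields. Hence the standard extension is adapted along $L$ for $H_{t,0}$.

Let $Z=(0,iy)$, a Killing field of $H_{t,0}$ which is tangent to $L$. For $\Lambda\ge0$ put
$$H_\Lambda=H_{t,0}+\Lambda\ip{Y,iy}^2.$$
By \eqref{cheeger} and Lemma \ref{clean}, its curvature is at least $c\dist(\cdot,\cZ)^2$. The standard extensions remain adapted.

Call a $K$--invariant quadratic form $h$ \emph{admissible} if, for every plane in $\cZ$, the fields $U,V$ annihilate $h_{\xi\xi},h_{\xi\eta},h_{\eta\eta}$ on $L$. Write the curvature of $H_\Lambda+\tau h$ as $\kappa_0+\tau K_1+\tau^2K_2+O(\tau^3)$. Then $K_1=0$ on $\cZ$ by Lemma \ref{adapted}. For $\sigma\in\cZ$ define
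$$\mathcal Q^\Lambda_\sigma(h)=\inf_{v\in T_\sigma\cG}\big(\tfrac12\Hess\kappa_0(v,v)+dK_1(v)+K_2(\sigma)\big).$$
Since $|K_1|\le C\sqrt{\kappa_0}$, the infimum is finite. It is a quadratic form in $h$, and for given $h$ and $\Lambda$ it is bounded uniformly in $\sigma$.

\begin{lem}\label{test}
Let $\mathcal C\subset\cG$ be closed, and suppose that $\mathcal Q^\Lambda_\sigma(h)>0$ for all $\sigma\in\cZ\cap\mathcal C$. Then $H_\Lambda+\tau h$ has $\kappa>0$ on $\mathcal C$ for all small $\tau>0$.
\end{lem}

\begin{proof}
Otherwise there are $\tau_j\to0$ and $\sigma_j\in\mathcal C$ with $\kappa(\sigma_j)\le0$. Their distances $d_j$ from $\cZ$ satisfy $cd_j^2\le C(\tau_jd_j+\tau_j^2)$, so $d_j=O(\tau_j)$. Expand about the nearest points of $\cZ$, divide by $\tau_j^2$ and pass to a subsequence. This gives $\mathcal Q^\Lambda_\sigma(h)\le0$ at a point of $\cZ\cap\mathcal C$.
\end{proof}

The next lemma is a form of the short fibre estimate of \cite{GFL1} (see also \cite{Ot}).

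\begin{lem}\label{short}
For admissible $h$,
$$\mathcal Q^\Lambda_\sigma(h)\ge\mathcal Q^0_\sigma(h)+\tfrac\Lambda4\big((Zh_{\xi\eta})^2-Zh_{\xi\xi}\,Zh_{\eta\eta}\big).$$
\end{lem}

\begin{proof}
Choose local coordinates in which $Z$ is a coordinate field and the standard extension of $\sigma$ consists of two coordinate differentials. Extend nearby covectors $\xi,\eta$ with constant coefficients. Then $p_1=\xi(Z)$ and $p_2=\eta(Z)$ are constants.

Let $H=H_0+\tau h$. Adding the $\Lambda$--term changes $H_{\xi\xi},H_{\xi\eta},H_{\eta\eta}$ by constants, and replaces $U,V$ by $U+\Lambda p_1Z$ and $V+\Lambda p_2Z$. We compare the two versions of \eqref{mario}, modulo terms of third order in $\tau$ and the displacement from $\sigma$.

For $\tau=0$, the field $Z$ annihilates the three functions and commutes with $U,V$. So the new second-derivative terms vanish at $\tau=0$, and each carries a factor $p_i$. Those which are linear in the $p_i$ have the form $\Lambda p_1(ZU+UZ)H_{\eta\eta}$, or are similar. Their $\tau$--derivatives without the factor $p_i$ vanish at $\sigma$, because $h$ is admissible, the extension is adapted and $Z$ is tangent to $L$. Thus all these terms are of third order.

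The gradient terms change by exactly $\frac\Lambda4\tau^2\big((Zh_{\xi\eta})^2-Zh_{\xi\xi}Zh_{\eta\eta}\big)$. The bracket $[U,V]$ vanishes at $\sigma$ when $\tau=0$, and it changes by $O(\tau|p|)$. Finally, increasing a cometric does not increase the lengths of vectors, so the last term of \eqref{mario} does not decrease to second order.
\end{proof}

Lemma \ref{short} is not enough on planes of type II. There we also use the directions normal to $\{\gamma=0\}$.

\begin{lem}\label{orth}
For all sufficiently large $t$ the following holds. Let $k(X,Y)$ be a complex-valued, real-bilinear form which is constant along the tori $T$ of type II. Let $h$ be admissible and equal to $2\Re(\bar\gamma k(X,Y))$ near $\{\gamma=0\}$. Then $\mathcal Q^0_\sigma(h)\ge\frac14|k(X,Y)|^2$ at every plane $\sigma$ of type II.
\end{lem}

\begin{proof}
Put $f=h_{\xi\eta}=\Re(\bar\gamma k)$, and let $k_0$ be the value of $k$ at $\sigma$. The tensor $h$ vanishes on $L$. So $U,V$ are unchanged there, and \eqref{mario} gives $K_2=\frac14|df|^2=\frac12|k_0|^2$. Here we used that $\gamma$ is $G$--invariant, so that the length of $d\gamma$ does not depend on $t$.

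Consider the two unitary reflections which act by $-1$ on $\C X$ and on $\C Y$ respectively. They are isometries preserving $\gamma$, $L$ and $\sigma$. Decompose $k$ into its four parity components. On $L$, the value $k(X,Y)$ comes entirely from the component which is odd under both reflections. Perturbing by any other component leaves the standard extension adapted along $L$, so it contributes nothing to $dK_1$, by Lemma \ref{adapted}. Hence $dK_1$ factors through the projection $v\mapsto v_-$ to the doubly odd part of $T_\sigma\cG$.

No non-zero vector tangent to $S$ at $(x,y)$ is doubly odd. So this part consists of the variations
$$\delta\xi=(\lambda Y,\,i\alpha Y),\qquad\delta\eta=(i\alpha'X,\,\lambda'X),\qquad\lambda,\lambda'\in\C,\quad\alpha,\alpha'\in\R.$$
By \eqref{RUV}, the first variation of $R(U,V)V$ is $-\frac12\nabla_V\nabla f$, and similarly for $R(V,U)U$. In these expressions $f$ may be replaced by the $G$--invariant function $\Re(\bar\gamma k_0)$, since the difference is critical along $T$. The geodesics of $H_{t,0}$ and $H_{0,0}$ with the same initial covector differ by a curve in $G$. So the Hessian of an invariant function, evaluated on covectors, is independent of $t$. Therefore $|dK_1(v_-)|\le C|k_0||v_-|$, with $C$ independent of $t$.

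Let $\mathcal F=[\mu(\xi),\mu(\eta)]$. Then
$$d\mathcal F(v_-)=(\lambda+\bar\lambda')yx^*-(\bar\lambda+\lambda')xy^*\pm2i\alpha(yy^*-YY^*)\pm2i\alpha'(xx^*-XX^*).$$
Its kernel is given by $\lambda+\bar\lambda'=\alpha=\alpha'=0$. This is tangent to the type II planes, where $K_1=0$. Hence, using equivariance,
$$|dK_1(v)|\le C|k_0||d\mathcal F(v_-)|\le C|k_0||d\mathcal F(v)|.$$
By \eqref{squares}, $\frac12\Hess\kappa_0(v,v)\ge\frac{t^3}4|d\mathcal F(v)|^2$. So $\mathcal Q^0_\sigma(h)\ge(\frac12-C^2t^{-3})|k_0|^2$.
\end{proof}

For $n=4$, let $j$ be an antilinear isometry of $\C^4$ with $j^2=-1$. Its commutant in $U(4)$ is $Sp(2)$, and the projection of $z\in\mathfrak u(4)$ to $\mathfrak{sp}(2)$ is $\hat z=\frac12(z+jzj^{-1})$. Put
$$\beta(X,Y)=\big((jx)^*X\big)\,\overline{\big((jy)^*Y\big)},\qquad k(X,Y)=\Re\beta+i\ip{\hat\mu_1,\hat\mu_2}.$$
These forms are invariant under $K$ and $Sp(2)$, and are constant along the tori $T$. Moreover $Z\Re\beta=2\Im\beta$. Let $\mathcal C$ be the set of planes in $\cG$ with $[\hat\mu(\xi),\hat\mu(\eta)]=0$.

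\begin{lem}\label{sp2}
On type II planes in $\mathcal C$ we have $|k|^2+(\Im\beta)^2>0$.
\end{lem}

\begin{proof}
We may assume $\beta=0$. Then $j$ interchanges $\Span_\C\{x,X\}$ with its orthogonal complement $\Span_\C\{y,Y\}$. On the first of these, $\hat\mu_1$ and $\hat\mu_2$ restrict to $\frac12\mu_1$ and $\frac12j\mu_2j^{-1}$. These are commuting elements of $\mathfrak{su}(2)$ of the same length, so they agree up to sign. Hence $\hat\mu_1=\pm\hat\mu_2\ne0$, and $\Im k\ne0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A}(1) and \ref{B}(2)]
The manifold $N^{11}$ was treated in Section \ref{s3}. Suppose that $n=4$, and fix $t$ as in Lemma \ref{orth}. Let $\chi$ be a cut-off function equal to $1$ near $0$ and supported in $[0,\frac12)$. Where $|\gamma|<1$, let $X^\perp,Y^\perp$ be the components of $X,Y$ orthogonal to $\Span_\C\{x,y\}$. Define
\begin{align*}
h_0&=|\omega|^2,\\
h_1&=\Im\big(\gamma^2(|X|^2-|Y|^2)+(X^*y)^2-(x^*Y)^2\big),\\
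h_2&=2\chi(|\gamma|)\Re\big(\bar\gamma\,k(X^\perp,Y^\perp)+\lambda\,\beta(X^\perp,Y^\perp)\big),
\end{align*}
and $h=h_0+\lambda_1h_1+\lambda_2h_2$, with $\lambda,\lambda_1,\lambda_2\in(0,1)$. All these forms are invariant under $K$ and $Sp(2)$.

They are also admissible. For $h_0$, the function $b_1$ is invariant under $X$, $Y$ and $G$. For $h_1$, we have $\gamma^2+(X^*y)^2=2(a^*y)(b^*y)$, and a similar identity for $Y$. So $h_1$ vanishes on planes of types II and III. On type I, with $q=e^{i\vartheta}$, its entries are
$$(h_1)_{\xi\xi}=\sin2\vartheta,\qquad(h_1)_{\xi\eta}=0,\qquad(h_1)_{\eta\eta}=-\sin2\vartheta.$$
Finally, $h_2$ vanishes on planes of types I and III. On type II its only non-zero entry is $(h_2)_{\xi\eta}=\lambda\Re\beta$, and the same holds for each of its two summands separately, with the first contributing zero.

We now apply Lemma \ref{short}. The constants below are independent of $\lambda,\lambda_1,\lambda_2$ and $\Lambda$.

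\emph{Type I.} Here $Z=\partial_\vartheta$ and $b_1=\cos^2\vartheta$, so
$$\mathcal Q^\Lambda(h)\ge-C+\tfrac\Lambda4(\sin^22\vartheta+4\lambda_1^2\cos^22\vartheta).$$

\emph{Type III.} On split planes,
$$2b_1=b_0+\Re\big((x^*y)(X^*Y)-(x^*Y)(X^*y)\big).$$
The last expression is the Hermitian product of the complex bivectors of $(x,X)$ and $(y,Y)$. On type III these are unit multiples of $v_1\wedge v_2$ and $v_1\wedge v_3$, for some unitary triple $v_1,v_2,v_3$. Rotating $v_3$ towards a suitable multiple of $v_2$ changes the real part of their product to first order, while $b_0$ is critical. So $[\omega_1,\omega_2]_\g\ne0$. By \eqref{oneill} and compactness, $\mathcal Q^0(h_0)\ge c>0$. Hence
$$\mathcal Q^\Lambda(h)\ge c-C(\lambda_1+\lambda_2).$$

\emph{Type II.} The standard extension is adapted along $L$ for every $H_{t,s}$, with $U,V$ constant multiples of $X,Y$. By Lemma \ref{adapted}, the curvature, its differential and its first variation in any admissible direction vanish at these planes for all $s$. So $h_0$ lies in the kernel of the form $\mathcal Q^0$. Lemma \ref{orth} now gives
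$$\mathcal Q^\Lambda(h)\ge\lambda_2^2\big(\tfrac14|k|^2+\Lambda\lambda^2(\Im\beta)^2-C\lambda\big)-C(\lambda_1\lambda_2+\lambda_1^2).$$

Choose $\lambda$ small, then $\lambda_2$ small, then $\lambda_1$ small compared with $\lambda_2$, and finally $\Lambda$ large. By Lemma \ref{sp2}, we obtain $\mathcal Q^\Lambda(h)>0$ on $\cZ\cap\mathcal C$. By Lemma \ref{test}, $H=H_\Lambda+\tau h$ has $\kappa>0$ on $\mathcal C$ for small $\tau>0$.

This cometric is $Sp(2)$--invariant. By \eqref{cheeger}, the curvature of $H+t'|\hat\mu|^2$ is at least
$$\kappa_H+\tfrac{t'^3}4|[\hat\mu(\xi),\hat\mu(\eta)]|^2.$$
By compactness this is positive on all of $\cG$ when $t'$ is large. So $M^{13}$ admits positive curvature.

For $n=3$ there are no planes of type II. The same argument applies with any $t>0$, with $\lambda_2=0$ and $\mathcal C=\cG$, and without the last step.
\end{proof}

\section{Topology of $M^{4n-3}$ and $N^{8n-5}$}\label{s5}

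Each manifold is the sphere bundle of $n$ copies of the Hopf line bundle $\ell$ over $\F P^{n-1}$. The Euler class vanishes for dimension reasons. So the cohomology rings are those of $\C P^{n-1}\times S^{2n-1}$ and $\HH P^{n-1}\times S^{4n-1}$ respectively. For $M^5$ the bundle $2\ell$ is spin, hence trivial as a real bundle over $S^2$, and $M^5=S^2\times S^3$.

In all other cases $H^4\cong\mathbb Z$, and the tangent bundle is stably the pull-back of $T\F P^{n-1}\oplus n\ell$. The first Pontrjagin class is therefore $2n$ times a generator for $M^{4n-3}$, and $4n-4$ times a generator for $N^{8n-5}$. For the corresponding products the multiples are $n$ and $2n-4$. Since rational Pontrjagin classes are topological invariants, none of these manifolds is homeomorphic to the corresponding product. For $M^{13}$ and $N^{11}$ this was shown by Kerin \cite{Ke}.

\end{document}
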